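\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\C}{\mathcal C}
\newcommand{\Ss}{\mathcal S}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\h}[1]{H^{\infty}(\Sigma_{#1})}
\newcommand{\ho}[1]{H^{\infty}_{0}(\Sigma_{#1})}
\newcommand{\dtt}{\frac{dt}{t}}
\newcommand{\dss}{\frac{ds}{s}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Positive contraction semigroups]{$H^\infty$ functional calculus and maximal regularity for positive contraction semigroups on noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the negative generator of any $c_0$-semigroup of positive contractions on a noncommutative $L^p$-space, $1<p<\infty$, has a bounded $H^\infty$ functional calculus on every sector of angle greater than $\frac\pi2$. The semigroup is given on a single $L^p$-space, and neither complete positivity, nor symmetry, nor a dilation is assumed. If the semigroup is analytic and the algebra is semifinite, we obtain an angle less than $\frac\pi2$, maximal regularity, and a maximal inequality. This extends theorems of Duong, Weis, and Le Merdy and Xu to the noncommutative setting.
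\end{abstract}

\maketitle

\noindent{\it Mathematics Subject Classification: Primary 47A60; Secondary 46L52, 47D06.}

\tableofcontents

\section{Introduction.}

Let $(T_t)_{t\geq0}$ be a $c_0$-semigroup of positive contractions on a commutative $L^p$-space, $1<p<\infty$, and let $-A$ be its generator. Three theorems govern the harmonic analysis of such a semigroup. Duong \cite{D}, extending work of Stein \cite{S} and Cowling \cite{C}, showed that $A$ has a bounded $\h\theta$ functional calculus for any $\theta>\frac\pi2$. Weis \cite{W2} showed that if the semigroup is analytic, then $A$ has maximal regularity, so that one may take some $\theta<\frac\pi2$ \cite{KW}. Le Merdy and Xu \cite{LX} then proved a maximal inequality for $\sup_t|T_tx|$. The classical proofs go back to the dilation theorems of Akcoglu \cite{A} and Fendler \cite{F}.

Junge, Le Merdy and Xu \cite{JLX} developed $H^\infty$ functional calculus and square functions on noncommutative $L^p$-spaces. They pointed out that the lack of a dilation theorem blocks the study of completely positive contraction semigroups on these spaces \cite[paragraph 3.C]{JLX}, and they asked whether every noncommutative diffusion semigroup has a bounded $H^\infty$ functional calculus. Soon afterwards it was shown in \cite{JL} that Akcoglu's dilation theorem fails for completely positive contractions on Schatten spaces. A bounded calculus has since been obtained for classes of semigroups which do have a dilation, see \cite{Ar} and the references therein. Junge, Ricard and Shlyakhtenko have announced that all unital completely positive diffusion semigroups belong to such a class.

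For positive operators given on one space $L^p(\M)$, recent work has dealt with ergodic theorems and growth estimates \cite{HRW,HLRX,CLR}. In particular, Akcoglu's maximal ergodic inequality has just been extended to all positive contractions \cite{Z}. Here we settle the question of functional calculus.

\begin{theorem}\label{A}
Let $\M$ be any von Neumann algebra, let $1<p<\infty$, and let $-A$ be the generator of a $c_0$-semigroup of positive contractions on $L^p(\M)$. For any $\theta\in(\frac\pi2,\pi)$, we have
$$
\norm{f(A)}\,\leq\,C_{p,\theta}\,\norm f_{\infty,\theta},\qquad f\in\ho\theta,
$$
where $C_{p,\theta}$ only depends on $p$ and $\theta$.
\end{theorem}

The translation semigroup shows that $\frac\pi2$ cannot be lowered. The theorem answers the question of \cite{JLX} for all positive diffusion semigroups (Corollary \ref{diff}). It also covers semigroups which are symmetric for a non tracial state and do not commute with the modular group (Corollary \ref{KMS}). For analytic semigroups we have the following two results.

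\begin{theorem}\label{B}
In Theorem \ref{A}, assume that $\M$ is semifinite and that $A$ is sectorial of type $\omega<\frac\pi2$. Let $q=\min\{p,p'\}$. Then $A$ has a bounded $\h\theta$ functional calculus for any
$$
\theta>\frac\pi2-(q-1)\Bigl(\frac\pi2-\omega\Bigr).
$$
In particular, $A$ has maximal $L^r$-regularity for any $1<r<\infty$.
\end{theorem}

\begin{theorem}\label{C}
Under the assumptions of Theorem \ref{B}, there is a constant $K$ with the following property. For any $x\in L^p(\M)_+$ there exists $a\in L^p(\M)_+$ such that $\norm a_p\leq K\norm x_p$ and $T_t(x)\leq a$ for all $t>0$.
\end{theorem}

Combined with \cite[Theorem 7.6]{JLX}, Theorem \ref{B} gives the Littlewood--Paley--Stein equivalence $\norm x_p\asymp\norm x_F$ on $\overline{R(A)}$, for the square function associated with $F(z)=ze^{-z}$. Theorem \ref{C} was proved in \cite{JX} for symmetric semigroups which are contractive on the whole $L^p$-scale. Our proof of it uses the ergodic theorem of \cite{Z}, whereas the proofs of Theorems \ref{A} and \ref{B} do not. Positivity is essential to our method, and we make no claim about semigroups which are not positive.

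The argument follows the pattern of P.~Stein's proof \cite{St} of the M.~Riesz theorem. Let $1<q<2$, let $x\geq0$ and let $f$ be real on $(0,\infty)$. Then $w=x+if(A)x$ has a positive real part, and this property persists along a positive semigroup. We compare the rates at which $\norm w_q^q$ and $\norm x_q^q$ are dissipated. Monotonicity of this kind is also the basis of \cite{S} and \cite{CD}. In the scalar case the comparison rests on the inequality $|w|\geq\re w$. Its operator version is false, but it survives for powers less than $1$, in the spirit of Kato's work on accretive operators \cite{Ka}. This is exactly the range needed when $q>1$.

Section 2 contains two convexity inequalities, which do not involve any semigroup. In Section 3 we show that the dissipation of the norm can be estimated from both sides by second differences. Theorem \ref{A} is proved in Section 4 for semifinite algebras. Section 5 treats analytic semigroups, and Section 6 treats the non tracial case.

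We use the notation of \cite[Sections 2 and 3]{JLX}. Thus $\Sigma_\theta$ is the open sector of half-angle $\theta$, and $\Gamma_\gamma$ is the boundary of $\Sigma_\gamma$. The algebra $\ho\theta$ consists of the analytic functions on $\Sigma_\theta$ which are dominated by $\min\{|z|^s,|z|^{-s}\}$ for some $s>0$. For such a function, $f(A)$ is defined by a Cauchy integral. We call $f$ {\it real} if it is real valued on $(0,\infty)$. Any $f$ can be written as $f_1+if_2$, where $f_1,f_2$ are real and their supremum norms on any sector are at most that of $f$. We refer to \cite{PX} for background on noncommutative $L^p$-spaces.

\section{Two convexity inequalities.}

\noindent{\it 2.A. Weighted Hilbertian norms.}

\smallskip
Until Section 6, $(\M,\tau)$ is a semifinite von Neumann algebra and $L^r=L^r(\M)$. We let $\Ss$ be the algebra of all elements of $\M$ whose supports have finite trace. We fix $1<q<2$ and we set
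$$
\sigma=1-\frac q2\,\in\,\Bigl(0,\frac12\Bigr),\qquad N(w)=\norm w_q^q .
$$
The function $N$ is convex and of class $C^1$ on $L^q$, regarded as a real Banach space. Its second differences are
$$
\Delta(w;h)=N(w+h)+N(w-h)-2N(w)\,\geq\,0 .
$$

Let $x\in L^q_+$. Since $\frac\sigma q+\frac12=\frac1q$, we have $x^\sigma L^2+L^2x^\sigma\subset L^q$. For $h\in L^q$ we define
$$
\norm h_x=\inf\bigl\{(\norm{\eta_1}_2^2+\norm{\eta_2}_2^2)^{\frac12}\,:\,h=x^\sigma\eta_1+\eta_2x^\sigma\bigr\}\ \in[0,\infty].
$$
By Hahn--Banach, $\norm h_x$ is the least $K$ such that
\begin{equation}\label{dual}
|\tau(yh)|\leq K\,[y]_x,\quad y\in L^{q'},\qquad\hbox{where }\ [y]_x^2=\norm{yx^\sigma}_2^2+\norm{x^\sigma y}_2^2 .
\end{equation}
Hence $\norm{\ }_x$ is convex and lower semicontinuous on $L^q$, and it satisfies Minkowski's inequality for $L^q$-valued integrals. The function $t\mapsto t^{2\sigma}$ is operator monotone, so (\ref{dual}) also shows that
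\begin{equation}\label{mono}
0\leq x\leq\lambda x'\quad\Longrightarrow\quad\norm h_{x'}\leq\lambda^\sigma\norm h_x .
\end{equation}

\bigskip\noindent{\it 2.B. An upper estimate.}

\smallskip
The next lemma is a variant of the results of \cite{Ka}.

\begin{lemma}\label{kato}
Let $w$ be a $\tau$-measurable operator such that $x=\frac12(w+w^*)\geq0$. Then $x^\sigma=c\,|w|^\sigma$ for some $c\in\M$ with $\norm c\leq C_q$.
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$, let $P_j$ and $Q_j$ be the spectral projections of $|w|$ and $x$ for the interval $[2^j,2^{j+1})$. The operator $P_jxP_j$ is the real part of $P_jwP_j$, hence $\norm{x^{\frac12}P_j}^2\leq2^{j+1}$. For the same reason, $x$ vanishes on the kernel of $w$. We deduce that
$$
\norm{Q_iP_j}\leq\min\{1,2^{\frac{j+1-i}2}\},\qquad i,j\in\mathbb Z .
$$
Since $0<\sigma<\frac12$, the sequence $\alpha_k=2^{\sigma(k+1)}\min\{1,2^{\frac{1-k}2}\}$ is summable over $\mathbb Z$. Let $\xi$ be a vector such that $P_j\xi=0$ for all but finitely many $j$. By Young's inequality,
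$$
\norm{x^\sigma\xi}^2\leq\sum_i\Bigl(\sum_j\alpha_{i-j}\,2^{\sigma j}\norm{P_j\xi}\Bigr)^2\leq\norm\alpha_{\ell^1}^2\,\norm{\,|w|^\sigma\xi}^2 .
$$
These vectors form a core for $|w|^\sigma$. Thus $|w|^\sigma\xi\mapsto x^\sigma\xi$ extends to a bounded operator $c$ which vanishes on the kernel of $w$. It commutes with the unitaries of $\M'$, and $x^\sigma=c|w|^\sigma$.
\end{proof}

\begin{proposition}\label{upper}
Let $w\in L^q$ be such that $x=\re w\geq0$. Then
$$
\Delta(w;h)\leq C_q\,\norm h_x^2,\qquad h\in L^q .
$$
\end{proposition}

\begin{proof}
Let $w=u|w|$ be the polar decomposition and let $\eta\in L^2$. Then $w\pm\eta|w|^\sigma=(u|w|^{\frac q2}\pm\eta)|w|^\sigma$. By the inequalities of H\"older and Young,
$$
N(w\pm\eta|w|^\sigma)\leq\norm{u|w|^{\frac q2}\pm\eta}_2^q\,N(w)^\sigma\leq\frac q2\,\norm{u|w|^{\frac q2}\pm\eta}_2^2+\sigma N(w).
$$
Adding these two inequalities gives $\Delta(w;\eta|w|^\sigma)\leq q\norm\eta_2^2$. By Lemma \ref{kato} we obtain that $\Delta(w;\eta x^\sigma)\leq C_q\norm\eta_2^2$. Since $w^*$ has the same real part as $w$, we also have
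$$
\Delta(w;x^\sigma\eta)=\Delta(w^*;\eta^*x^\sigma)\leq C_q\norm\eta_2^2 .
$$
To conclude, note that $2\Delta(w;h_1+h_2)\leq\Delta(w;2h_1)+\Delta(w;2h_2)$ by convexity.
\end{proof}

\bigskip\noindent{\it 2.C. A lower estimate.}

\begin{proposition}\label{lower}
Let $x\in L^q_+$ and let $h=h^*$ be such that $-x\leq h\leq x$. Then
$$
\norm h_x^2\leq C_q\,\Delta(x;h).
$$
\end{proposition}

\begin{proof}
Assume first that $\tau$ is finite and that $x$ is bounded and invertible. For $|s|\leq\frac12$ let $a=x+sh$, so that $\frac12x\leq a\leq2x$. Let $L$ and $R$ be the left and right multiplications by $a$ on $L^2$. We have $\frac d{ds}N(a)=q\,\tau(a^{q-1}h)$. Differentiating the formula
$$
a^{q-1}=c_q\int_0^\infty\bigl(1-\lambda(\lambda+a)^{-1}\bigr)\lambda^{q-2}\,d\lambda,
$$
we find that $\frac{d^2}{ds^2}N(a)=q\,\langle m(L,R)h,h\rangle_{L^2}$, where
$$
m(\alpha,\beta)=\frac{\alpha^{q-1}-\beta^{q-1}}{\alpha-\beta}\,\geq\,(q-1)\max\{\alpha,\beta\}^{q-2}\,\geq\,\frac{q-1}{\alpha^{2\sigma}+\beta^{2\sigma}} .
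$$
Now $\langle(L^{2\sigma}+R^{2\sigma})^{-1}h,h\rangle=\norm h_a^2$, and $\norm h_x\leq2^\sigma\norm h_a$ by (\ref{mono}). Therefore
$$
\Delta(x;h)\geq\Delta\Bigl(x;\frac h2\Bigr)=\int_{-\frac12}^{\frac12}\Bigl(\frac12-|s|\Bigr)\frac{d^2}{ds^2}N(x+sh)\,ds\geq\frac{q(q-1)}8\,\norm h_x^2 .
$$

In general, let $P_n$ be the spectral projection of $x$ for $[\frac1n,n]$. The first case applies to $P_nx$ and $P_nhP_n$ in $P_n\M P_n$. Since $P_nx\leq x$, it gives
$$
\norm{P_nhP_n}_x^2\leq C_q\,\Delta(P_nx;P_nhP_n).
$$
The support of $h$ is contained in that of $x$, hence $P_nx\to x$ and $P_nhP_n\to h$ in $L^q$. The result follows by lower semicontinuity.
\end{proof}

\section{Dissipation along a resolvent.}

In this section and the next one, $(T_t)_{t\geq0}$ is a $c_0$-semigroup of positive contractions on $L^q$ with generator $-A$. We fix $\theta\in(\frac\pi2,\pi)$. The letter $C$ denotes constants which only depend on $q$ and $\theta$.

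\bigskip\noindent{\it 3.A. The resolvent of the square root.}

\smallskip
For $t>0$ and $w\in L^q$ we set
$$
V_t=(1+tA^{\frac12})^{-1},\qquad w_t=V_tw,\qquad\chi_t(r)=\frac{t\sqrt r}{1+t^2r}\quad(r>0).
$$
Kato's formula $V_t=\frac1\pi\int_0^\infty\chi_t(r)(r+A)^{-1}dr$ and the Laplace formula give
\begin{equation}\label{kernel}
V_t=\int_0^\infty\rho_t(s)\,T_s\,ds,\qquad\hbox{where }\ \rho_t(s)=\frac1\pi\int_0^\infty e^{-sr}\chi_t(r)\,dr .
\end{equation}
The function $\rho_t$ is a decreasing probability density, so $V_t$ is a positive contraction. We have $w_t\to w$ as $t\to0$, and the resolvent equation yields
\begin{equation}\label{res}
t\,\frac d{dt}w_t=V_tw_t-w_t,\qquad V_{\lambda t}\bigl(\lambda+(1-\lambda)V_t\bigr)=V_t\quad(0<\lambda\leq1).
\end{equation}
Let $\mu(s,t)=\min\{\frac st,\frac ts\}$. It is plain that
\begin{equation}\label{chi}
\chi_s\leq\mu(s,t)^{-1}\chi_t\qquad\hbox{and}\qquad\chi_s\chi_t\leq\mu(s,t).
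\end{equation}
Consequently, for any $x\in L^q_+$,
\begin{equation}\label{harnack}
x_s\leq\mu(s,t)^{-1}x_t\qquad\hbox{and}\qquad V_tx_t\leq2x_t .
\end{equation}
The second inequality is obtained from the first one by letting $s$ decrease to $t$ and using (\ref{res}).

We let $\C_t$ be the set of all real $F\in\ho\theta$ such that $|F(z)|\leq\chi_t(|z|)$ on $\Sigma_\theta$.

\begin{lemma}\label{dom}
There is a constant $c>0$, only depending on $\theta$, such that $V_t+cF(A)$ and $V_t-cF(A)$ are positive contractions for any $t>0$ and any $F\in\C_t$.
\end{lemma}

\begin{proof}
Let $\frac\pi2<\gamma<\theta$ and $\delta=|\cos\gamma|$. Inserting the Laplace formula in the Cauchy integral, we get
\begin{equation}\label{k}
F(A)=\int_0^\infty k(s)\,T_s\,ds,\qquad k(s)=\frac{-1}{2\pi i}\int_{\Gamma_\gamma}F(z)e^{sz}\,dz .
\end{equation}
The function $k$ is real valued because $F$ is real. Its integral is $\frac1{2\pi i}\int_{\Gamma_\gamma}F(z)\frac{dz}z=0$. Moreover
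$$
|k(s)|\leq\frac1\pi\int_0^\infty e^{-\delta sr}\chi_t(r)\,dr\leq\delta^{-\frac32}\rho_t(s).
$$
Thus $\rho_t\pm\delta^{\frac32}k$ are probability densities.
\end{proof}

Formula (\ref{k}) holds for any real $F\in\ho\theta$, with $k$ real valued and integrable. Hence $F(A)$ preserves selfadjoint elements for any such $F$.

\bigskip\noindent{\it 3.B. Dissipation and second differences.}

\smallskip
For $w\in L^q$ and $t>0$ we define the dissipation of $w$ by
$$
D_w(t)=N(w_t)-N(V_tw_t)\,\geq\,0 .
$$
The next result only uses contractivity and convexity.

\begin{proposition}\label{defect}
Let $w\in L^q$ and let $b_t=\frac14w_{4t}+\frac34V_{4t}w_{4t}$. Then
\begin{equation}\label{total}
\int_0^\infty D_w(t)\,\dtt\leq N(w),
\end{equation}
and
\begin{equation}\label{reverse}
N(w)\leq\lim_{t\to\infty}N(w_t)+\int_0^\infty\bigl[\Delta(w_t;w_t-V_tw_t)+2\Delta(b_t;w_t-b_t)\bigr]\,\dtt .
\end{equation}
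\end{proposition}

\begin{proof}
Let $d_t=w_t-V_tw_t$. By (\ref{res}), $-t\frac d{dt}N(w_t)$ is the derivative of $N$ at $w_t$ in the direction $d_t$. By convexity, this derivative lies between $N(w_t)-N(w_t-d_t)$ and $N(w_t+d_t)-N(w_t)$. That is,
\begin{equation}\label{deriv}
D_w(t)\leq-t\,\frac d{dt}N(w_t)\leq D_w(t)+\Delta(w_t;d_t).
\end{equation}
The first inequality gives (\ref{total}).

Now fix $t$. The function $\Phi(v)=N(v)-N(V_tv)$ is nonnegative on $L^q$. Hence for any $b,h\in L^q$,
\begin{align*}
\Phi(b+h)&\leq\Phi(b+h)+\Phi(b-h)\\
&=2\Phi(b)+\Delta(b;h)-\Delta(V_tb;V_th)\ \leq\ 2\Phi(b)+\Delta(b;h).
\end{align*}
We take $b=b_t$ and $h=w_t-b_t$. By (\ref{res}) we have $V_tb_t=V_{4t}w_{4t}$. Hence the convexity of $N$ gives $\Phi(b_t)\leq\frac14D_w(4t)$, and so
$$
D_w(t)\leq\frac12\,D_w(4t)+\Delta(b_t;w_t-b_t).
$$
The integral in (\ref{total}) is finite and invariant under dilations. It is therefore at most $2\int_0^\infty\Delta(b_t;w_t-b_t)\,\dtt$. Integrating the second inequality of (\ref{deriv}) yields (\ref{reverse}).
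\end{proof}

Conversely, the dissipation of a positive element controls its increments.

\begin{lemma}\label{energy}
Let $x\in L^q_+$, $t>0$ and $F\in\C_t$. Then
$$
\norm{F(A)x_t}_{x_t}^2\leq C\,D_x(t)\qquad\hbox{and}\qquad\norm{x_t-V_tx_t}_{x_t}^2\leq C\,D_x(t).
$$
\end{lemma}

\begin{proof}
Let $g=V_tx_t$ and $h=cF(A)x_t$. By Lemma \ref{dom}, we have $g\pm h\geq0$ and $N(g\pm h)\leq N(x_t)$. Thus $-g\leq h\leq g$ and $\Delta(g;h)\leq2D_x(t)$. Proposition \ref{lower} gives $\norm h_g^2\leq CD_x(t)$. Since $g\leq2x_t$, the first estimate follows from (\ref{mono}).

Next let $m=\frac12(x_t+g)$ and $h=\frac12(x_t-g)$. Then $-m\leq h\leq m$ and $m\leq2x_t$. By (\ref{res}) we have $g=V_{t/2}m$, hence $N(m)\geq N(g)$. Thus
$$
\Delta(m;h)=N(x_t)+N(g)-2N(m)\leq D_x(t),
$$
and we conclude as before.
\end{proof}

\section{Bounded $H^\infty$ functional calculus.}

For $t>0$ we consider the real functions
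$$
\phi_t(z)=\frac{t\sqrt z}{(1+t\sqrt z)^2},\qquad\psi_t(z)=\frac1{1+t\sqrt z}-\frac{1+t\sqrt z}{(1+4t\sqrt z)^2}.
$$
The increments in (\ref{reverse}) are $w_t-V_tw_t=\phi_t(A)w$ and $w_t-b_t=\psi_t(A)w$. Since $\re\sqrt z>0$ on $\Sigma_\theta$, we have $\phi_t\in\C_t$ and $\psi_t\in C\,\C_t$.

For a real $f\in\h\theta$, we let $\kappa(f)$ be the least constant such that
\begin{equation}\label{kappa}
\norm{(Ff\phi_s)(A)x}_{x_s}\leq\kappa(f)\,D_x(s)^{\frac12},\qquad s>0,\ F\in\C_s,\ x\in L^q_+ .
\end{equation}
The following proposition is the common step in the proofs of our three theorems.

\begin{proposition}\label{main}
Let $f\in\h\theta$ be real.
\begin{enumerate}
\item[(1)] We have $\kappa(f)\leq C\norm f_{\infty,\theta}$.
\item[(2)] For any $x\in L^q_+$,
$$
\int_0^\infty\bigl[\norm{(\phi_tf)(A)x}_{x_t}^2+\norm{(\psi_tf)(A)x}_{x_t}^2\bigr]\,\dtt\leq C\,\kappa(f)^2N(x).
$$
\item[(3)] If $f\in\ho\theta$, then $\norm{f(A)}\leq C\kappa(f)$.
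\end{enumerate}
\end{proposition}

\begin{proof}
(1): We have $(Ff\phi_s)(A)x=G(A)x_s$, where
$$
G(z)=F(z)f(z)\,\frac{s\sqrt z}{1+s\sqrt z}.
$$
If $\norm f_{\infty,\theta}\leq1$, then $G\in\C_s$ and Lemma \ref{energy} applies.

\smallskip
(2): Let $\xi_t$ be either $\phi_t$ or $\psi_t$. For any $z\in\Sigma_\theta$ we have $30\int_0^\infty\phi_s(z)^3\,\dss=1$. By Fubini's Theorem in the Cauchy integral,
$$
(\xi_tf)(A)x=\int_0^\infty(F_{s,t}\,f\phi_s)(A)x\,\dss,\qquad\hbox{where }\ F_{s,t}=30\,\xi_t\phi_s^2 .
$$
According to (\ref{chi}), $F_{s,t}$ belongs to $C\mu(s,t)\,\C_s$. Moreover $\norm{\ }_{x_t}\leq\mu(s,t)^{-\sigma}\norm{\ }_{x_s}$ by (\ref{mono}) and (\ref{harnack}). Thus
$$
\norm{(\xi_tf)(A)x}_{x_t}\leq C\kappa(f)\int_0^\infty\mu(s,t)^{1-\sigma}D_x(s)^{\frac12}\,\dss .
$$
The right hand side is a convolution on the multiplicative group, with an integrable kernel. Hence (2) follows from Young's inequality and (\ref{total}).

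\smallskip
(3): By homogeneity we may assume that $\kappa(f)\leq1$, and we have to show that $\norm{f(A)}\leq C$. Let $x\in L^q_+$ and set
$$
w=x+i\,f(A)x .
$$
As $f(A)x$ is selfadjoint, we have $\re w_t=x_t$, and by (\ref{harnack}),
$$
\re b_t\geq\frac14\,x_{4t}\geq\frac1{16}\,x_t .
$$
Proposition \ref{upper} and (\ref{mono}) therefore give
$$
\Delta(w_t;\phi_t(A)w)+2\Delta(b_t;\psi_t(A)w)\leq C\bigl[\norm{\phi_t(A)w}_{x_t}^2+\norm{\psi_t(A)w}_{x_t}^2\bigr].
$$
We apply (2) to $f$ and to the constant function $1$, for which $\kappa(1)\leq C$ by (1). This shows that the integral in (\ref{reverse}) is at most $CN(x)$.

By dominated convergence in the Cauchy integral, $V_tf(A)\to0$ as $t\to\infty$. Hence $\lim_tN(w_t)\leq N(x)$. We obtain that $N(w)\leq CN(x)$, and so $\norm{f(A)x}_q\leq C\norm x_q$. Finally, any element of the unit ball of $L^q$ has the form $\sum_{k=0}^3i^kx_k$ with $x_k\geq0$ and $\norm{x_k}_q\leq1$.
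\end{proof}

\begin{proof}[Proof of Theorem \ref{A} for semifinite $\M$]
If $p<2$, apply (1) and (3) above with $q=p$, after splitting $f$ into two real functions. If $p>2$, the adjoint semigroup is a $c_0$-semigroup of positive contractions on $L^{p'}$, and the result follows by duality. If $p=2$, this is the classical consequence of von Neumann's inequality for contraction semigroups on Hilbert space.
\end{proof}

Recall that a noncommutative diffusion semigroup is a $w^*$-continuous semigroup of normal contractions on $\M$ which are selfadjoint with respect to $\tau$. By \cite[Proposition 5.8]{JLX}, if its $L^p$-generators have a bounded calculus for all $p$ and all angles greater than $\frac\pi2$, then the angle can be lowered to $\omega_p=\pi|\frac1p-\frac12|$. We deduce the following.

\begin{corollary}\label{diff}
Let $(T_t)_{t\geq0}$ be a noncommutative diffusion semigroup such that each $T_t$ is positive. For any $1<p<\infty$ and any $\theta>\omega_p$, its negative generator on $L^p(\M)$ has a bounded $\h\theta$ functional calculus.
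\end{corollary}

\section{Analytic semigroups.}

\noindent{\it 5.A. An interpolation lemma.}

\smallskip
As in Weis's proof \cite{W2}, we shall interpolate between an $L^q$-estimate coming from analyticity and an estimate coming from positivity. The use of triangular projections to interpolate weighted norms goes back to \cite{JP,RX}. We recall that if $(P_j)_j$ is a finite family of mutually orthogonal projections of $\M$ and $1<r<\infty$, then $v\mapsto\sum_{i\geq j}P_ivP_j$ is bounded on $L^r$, with a norm bound only depending on $r$ \cite[Section 8]{PX}.

\begin{lemma}\label{interp}
Let $x\in L^q_+$. Let $R_+,R_-$ be positive contractions on $L^q$ such that $R_\pm x\leq4x$, and let $S=R_+-R_-$. Then for any $h\in L^q$ with $\norm h_x<\infty$,
$$
\norm{Sh}_x\leq C_q\,\norm S^{q-1}\norm h_x .
$$
\end{lemma}

\begin{proof}
We define $r$ by $\frac1r=1-\frac1{2q}=\frac12+\frac1{2q'}$. Let $R$ be either $R_+$ or $R_-$. Our first step is to show that
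\begin{equation}\label{schwarz}
\norm{R^*(y)x^{\frac12}}_r\leq2\bigl(\norm{yx^{\frac12}}_r+\norm{x^{\frac12}y}_r\bigr),\qquad y\in\Ss .
\end{equation}
It suffices to prove that $\norm{R^*(y)x^{\frac12}}_r\leq2\norm{yx^{\frac12}}_r$ when $y=y^*$. Let $P$ be the support of $y$, and let $a$ be a positive invertible element of $P\M P$. We use Choi's form of the Kadison inequality \cite{Ch},
$$
\begin{pmatrix}R^*(a)&R^*(y)\\R^*(y)&R^*(ya^{-1}y)\end{pmatrix}\geq0 .
$$
Indeed, by the spectral theorem for $a^{-\frac12}ya^{-\frac12}$, this matrix is a limit of sums of terms $\bigl(\begin{smallmatrix}1&\lambda\\\lambda&\lambda^2\end{smallmatrix}\bigr)\otimes R^*(a^{\frac12}Ea^{\frac12})$, where $\lambda$ is real and $E$ is a projection. Hence $R^*(y)=R^*(a)^{\frac12}\,c\,R^*(ya^{-1}y)^{\frac12}$ for some contraction $c\in\M$. By H\"older's inequality,
$$
\norm{R^*(y)x^{\frac12}}_r^2\leq\norm a_{q'}\,\tau\bigl(R(x)\,ya^{-1}y\bigr)\leq4\,\norm a_{q'}\,\tau(a^{-1}yxy).
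$$
Let $a$ be the truncation of $(yxy)^{\frac r{2q'}}$ between $\frac1n$ and $n$. As $n\to\infty$, the right hand side tends to $4\norm{yx^{\frac12}}_r^2$. This proves (\ref{schwarz}).

\smallskip
Since $S$ preserves adjoints, it now suffices by (\ref{dual}) to show that
\begin{equation}\label{goal}
|\tau(y\,S(x^\sigma\eta))|\leq C_q\norm S^{q-1}\,[y]_x\,\norm\eta_2,\qquad y\in L^{q'},\ \eta\in L^2 .
\end{equation}
By density we may assume that $y,\eta\in\Ss$ and that for some $n$, we have $\eta=1_{[\frac1n,n]}(x)\eta$ and $y=1_{[0,n]}(x)\,y\,1_{[0,n]}(x)$.

Fix integers $j_0<j_1$ with $2^{j_1}>n$. Let $P_{j_0}=1_{[0,2^{j_0+1})}(x)$, and let $P_j=1_{[2^j,2^{j+1})}(x)$ for $j_0<j\leq j_1$. For $\zeta\in\mathbb C$ we set
$$
Z^\zeta(v)=\sum_{i,j}2^{\zeta\max\{i,j\}}P_ivP_j .
$$
The element $\gamma=Z^\sigma(y)$ satisfies $\norm\gamma_2\leq[y]_x+2^{\sigma j_0}\norm y_2$. Letting $j_0\to-\infty$ at the end, it is enough to prove (\ref{goal}) with $\norm\gamma_2$ in the place of $[y]_x$. We normalize so that $\norm\gamma_2=\norm\eta_2=1$.

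Let $\eta=u|\eta|$ and $\gamma=v|\gamma|$ be the polar decompositions. For $0\leq\re\zeta\leq1$ we define
$$
h(\zeta)=x^{\frac\zeta2}u|\eta|^{\frac{2-\zeta}q},\qquad\gamma(\zeta)=v|\gamma|^{2-\frac{2-\zeta}q},\qquad y(\zeta)=Z^{-\frac\zeta2}(\gamma(\zeta)).
$$
The function $\Psi(\zeta)=\tau(y(\zeta)\,Sh(\zeta))$ is bounded and analytic on the closed strip. Its value at $\zeta=2-q$ is $\tau(y\,S(x^\sigma\eta))$.

Assume that $\re\zeta=0$. Then $\norm{h(\zeta)}_q=\norm{\gamma(\zeta)}_{q'}=1$. On each of the two triangular parts, $Z^{-\frac\zeta2}$ is a left or right multiplication by a contraction. Hence $\norm{y(\zeta)}_{q'}\leq C_q$, and $|\Psi(\zeta)|\leq C_q\norm S$.

Assume now that $\re\zeta=1$. Then $h(\zeta)=x^{\frac12}\beta$ with $\norm\beta_{2q}=1$, and $\norm{\gamma(\zeta)}_r=1$. Since $xP_i\leq2^{i+1}P_i$, we have
$$
\norm{x^{\frac12}y(\zeta)}_r\leq\sqrt2\,\Bigl\Vert\sum_{i,j}2^{\frac{i-\zeta\max\{i,j\}}2}P_i\gamma(\zeta)P_j\Bigr\Vert_r\leq C_q .
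$$
Indeed, the part $i\geq j$ is controlled by the triangular projection, and for $l\geq1$ the diagonal $j=i+l$ has norm at most $2^{-\frac l2}$. Likewise $\norm{y(\zeta)x^{\frac12}}_r\leq C_q$. By (\ref{schwarz}) applied to $R_+$ and $R_-$, we get $|\Psi(\zeta)|\leq C_q$.

The three lines theorem now gives $|\Psi(2-q)|\leq C_q\norm S^{q-1}$.
\end{proof}

\bigskip\noindent{\it 5.B. Reduction of the angle.}

\begin{proof}[Proof of Theorem \ref{B}]
On Hilbert space, a bounded $H^\infty$ calculus for one angle implies one for every angle greater than the type \cite{M}. This settles the case $p=2$. By duality we may therefore assume that $p=q<2$. We fix angles $\omega<\nu<\frac\pi2<\theta<\pi$, and we now allow constants to depend on $\nu$ and $A$.

Let $f\in\h\theta$ be real, with $\norm f_{\infty,\theta}=1$. Let $s>0$, $F\in\C_s$ and $x\in L^q_+$. By Lemma \ref{dom}, the operators $R_\pm=V_s\pm c(Ff)(A)$ are positive contractions. Their sum is $2V_s$, hence $R_\pm x_s\leq4x_s$ by (\ref{harnack}). Computing the Cauchy integral along $\Gamma_\gamma$ with $\omega<\gamma<\nu$, we see that $\norm{(Ff)(A)}\leq C\norm f_{\infty,\nu}$.

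We apply Lemma \ref{interp} with the weight $x_s$ and with $h=\phi_s(A)x=x_s-V_sx_s$. Using the second estimate of Lemma \ref{energy}, we obtain that $\kappa(f)\leq C\norm f_{\infty,\nu}^{q-1}$. By homogeneity,
\begin{equation}\label{gain}
\kappa(f)\leq C\,\norm f_{\infty,\nu}^{q-1}\,\norm f_{\infty,\theta}^{2-q}
\end{equation}
for any real $f\in\h\theta$. By Proposition \ref{main} (3), $\norm{f(A)}$ satisfies the same estimate for all $f\in\ho\theta$.

We have $L^q=\ker A\oplus\overline{R(A)}$, and $f(A)$ vanishes on $\ker A$. Let $A_0$ be the part of $A$ in $\overline{R(A)}$. The functions $g_n(z)=n^2z(n+z)^{-1}(1+nz)^{-1}$ are uniformly bounded on $\Sigma_\theta$, and $g_n(A_0)$ converges strongly to the identity. Applying our estimate to $f(z)=z^{iu}g_n(z)$, we get
$$
\norm{A_0^{iu}}\leq Ce^{\theta_1|u|},\quad u\in\mathbb R,\qquad\hbox{where }\ \theta_1=(q-1)\nu+(2-q)\theta .
$$
By \cite[Theorem 5.4]{CDMY}, an operator which has a bounded $H^\infty$ calculus for some angle and whose imaginary powers satisfy this estimate has a bounded calculus for every angle greater than $\theta_1$. Theorem \ref{A} provides the first hypothesis. Letting $\nu\to\omega$ and $\theta\to\frac\pi2$, we obtain the stated range of angles.

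Finally $L^p(\M)$ is a UMD space. On such a space, a bounded $H^\infty$ calculus of angle less than $\frac\pi2$ implies maximal $L^r$-regularity for all $1<r<\infty$, by \cite[Theorem 5.3]{KW} and \cite[Theorem 4.2]{W1}.
\end{proof}

\bigskip\noindent{\it 5.C. The maximal inequality.}

\begin{lemma}\label{pos}
For any $x\in L^q_+$ and any selfadjoint $h\in L^q$, we have $N((h-x)_+)\leq2\norm h_x^2$.
\end{lemma}

\begin{proof}
Let $v=(h-x)_+$ and $y=v^{q-1}$. Then $\tau(yh)=\tau(v^q)+\tau(v^{q-1}x)$. We integrate the scalar inequality $\alpha^{2q-2}\beta^{2-q}\leq\alpha^q+\alpha^{q-1}\beta$ against the positive measure $E\times E'\mapsto\tau(1_E(v)1_{E'}(x))$. This gives
$$
[y]_x^2=2\tau(v^{2q-2}x^{2-q})\leq2\tau(yh).
$$
Since $\tau(yh)\leq\norm h_x[y]_x$, we deduce that $N(v)\leq\tau(yh)\leq2\norm h_x^2$.
\end{proof}

We shall use the following theorem from \cite{Z}. If $T$ is a positive contraction on $L^p(\M)$, $1<p<\infty$, and if $x\in L^p(\M)_+$, then there exists $a\in L^p(\M)_+$ such that $\norm a_p\leq C_p\norm x_p$ and $\frac1n\sum_{k=0}^{n-1}T^kx\leq a$ for all $n\geq1$.

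\begin{proof}[Proof of Theorem \ref{C}]
Let $x\in L^p_+$. We apply the above theorem to $T_\varepsilon$ and take a weak limit of the majorants as $\varepsilon\to0$. This yields $a_0\in L^p_+$ such that $\norm{a_0}_p\leq C_p\norm x_p$ and
$$
M_tx:=\frac1t\int_0^tT_sx\,ds\leq a_0,\qquad t>0 .
$$
Let $h_s=-sAT_sx$, so that $T_tx=M_tx+\frac1t\int_0^th_s\,ds$. We claim that there is a continuous function $s\mapsto v_s\in L^p_+$ such that
\begin{equation}\label{claim}
h_s\leq a_0+v_s\qquad\hbox{and}\qquad\int_0^\infty\norm{v_s}_p^p\,\dss\leq C\norm x_p^p .
\end{equation}
Taking this for granted, let $W_k=\int_{2^k}^{2^{k+1}}v_s\,\dss$ and $b=(\sum_{k\in\mathbb Z}W_k^p)^{\frac1p}$. Then $\norm b_p\leq C\norm x_p$, and $W_k\leq b$ for all $k$ by operator monotonicity. Hence $\frac1t\int_0^tv_s\,ds\leq4b$, and $T_tx\leq2a_0+4b$ for all $t>0$.

It remains to prove (\ref{claim}). Assume first that $p\geq2$. By Theorem \ref{B}, we have $\norm{\sum_k\pm h_{2^ks}}_p\leq C\norm x_p$ for all $s>0$ and all finite sums with signs. Since $L^p$ has cotype $p$, we may take $v_s=|h_s|$.

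Assume now that $p=q<2$, and choose $\nu$ and $\theta$ so that $\theta_1<\frac\pi2$. By (\ref{gain}) and Proposition \ref{main} (2), applied to $\cos(u\log z)$ and $\sin(u\log z)$, the function $f_u(z)=z^{-iu}$ satisfies
$$
\int_0^\infty\norm{(\phi_tf_u)(A)x}_{x_t}^2\,\dtt\leq Ce^{2\theta_1|u|}N(x),\qquad u\in\mathbb R .
$$
We have $ze^{-z}=\phi_1(z)G(z)$ with $G(z)=(z^{\frac12}+2z+z^{\frac32})e^{-z}$. The Mellin transform of $G$ is
$$
\widehat G(u)=\Gamma(\tfrac12+iu)+2\Gamma(1+iu)+\Gamma(\tfrac32+iu)=O\bigl((1+|u|)e^{-\frac\pi2|u|}\bigr).
$$
By Mellin inversion and Fubini's Theorem,
$$
h_{t^2}=\frac{-1}{2\pi}\int_{-\infty}^\infty\widehat G(u)\,t^{-2iu}\,(\phi_tf_u)(A)x\,du .
$$
Minkowski's inequality now gives $\int_0^\infty\norm{h_{t^2}}_{x_t}^2\,\dtt\leq CN(x)$.

Since $\rho_t$ is a decreasing probability density, $x_t$ is an average of the $M_sx$, and hence $x_t\leq a_0$. By Lemma \ref{pos}, $v_s=(h_s-x_{\sqrt s})_+$ satisfies (\ref{claim}).
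\end{proof}

\section{The non tracial case.}

Let $\M$ be an arbitrary von Neumann algebra. We now let $L^r(\M)$ denote Haagerup's spaces, with the functional $tr$ on $L^1(\M)$ in the place of $\tau$.

\begin{proof}[End of the proof of Theorem \ref{A}]
Paragraph 2.A, the proof of Proposition \ref{upper}, and Sections 3 and 4 only use H\"older's inequality, duality, the order structure and the smoothness of the norm. These are available in Haagerup's spaces. Thus we only have to extend Lemma \ref{kato} and Proposition \ref{lower}.

The elements of $L^q(\M)$ are measurable operators affiliated with a semifinite crossed product, in which Lemma \ref{kato} applies. The operator $c$ is determined by the relation $x^\sigma=c|w|^\sigma$ and by the fact that it vanishes on the kernel of $w$. The dual action multiplies $x^\sigma$ and $|w|^\sigma$ by the same scalar. Hence it fixes $c$, which means that $c\in\M$.

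By (\ref{dual}), Proposition \ref{lower} amounts to the inequality
\begin{equation}\label{last}
|tr(yh)|^2\leq C_q\,\Delta(x;h)\,[y]_x^2,\qquad y\in L^{q'}(\M),\quad-x\leq h\leq x .
\end{equation}
The elements $x,h,y$ lie in a $\sigma$-finite corner, so we may assume that $\M$ is $\sigma$-finite. By Haagerup's reduction theorem \cite[Theorems 2.1 and 3.1]{HJX}, there is a von Neumann algebra $\R\supset\M$ with $L^r(\M)\subset L^r(\R)$, and an increasing sequence of finite subalgebras $\R_n\subset\R$ with the following property. The state preserving conditional expectations onto the $\R_n$ induce positive contractions $\mathbb E_n\colon L^r(\R)\to L^r(\R_n)$, which converge strongly to the identity for $1\leq r<\infty$. All these inclusions respect products, powers and $tr$.

Inequality (\ref{last}) holds for $\mathbb E_nx$, $\mathbb E_nh$ and $\mathbb E_ny$, because $\R_n$ is finite. The map $x\mapsto x^\sigma$ is continuous from $L^q(\R)_+$ into $L^{\frac q\sigma}(\R)$ \cite{R}. We may therefore pass to the limit.
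\end{proof}

In \cite[Corollary 11.2]{JLX}, a bounded calculus is obtained for semigroups which satisfy Rota's dilation property with respect to a state. We can now dispense with this assumption, and with any commutation with the modular group.

\begin{corollary}\label{KMS}
Let $\varphi$ be a normal faithful state on $\M$. Let $(T_t)_{t\geq0}$ be a $w^*$-continuous semigroup of normal positive contractions on $\M$ such that $\varphi\circ T_t\leq\varphi$. For $1<p<\infty$, let $-A_p$ be the generator of its extension to $L^p(\M,\varphi)$.
\begin{enumerate}
\item[(1)] $A_p$ has a bounded $\h\theta$ functional calculus for any $\theta>\frac\pi2$.
\item[(2)] If $A_2$ is selfadjoint, the same holds for any $\theta>\omega_p$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Theorem 5.1]{HJX}, the maps $\varphi^{\frac1{2p}}x\varphi^{\frac1{2p}}\mapsto\varphi^{\frac1{2p}}T_t(x)\varphi^{\frac1{2p}}$ extend to positive contractions on $L^p(\M,\varphi)$. They form a weakly continuous semigroup, hence a $c_0$-semigroup. So (1) follows from Theorem \ref{A}.

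These extensions are consistent for the symmetric interpolation scale of Kosaki \cite{Ko}. The proof of \cite[Proposition 5.8]{JLX} only interpolates imaginary powers between $L^2$ and another space of the scale. It therefore applies here and yields (2).
\end{proof}

\end{document}
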